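\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lsl}{\lessapprox}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}
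\newcommand{\loc}{\mathrm{loc}}
\newcommand{\lo}{\mathrm{lo}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Large solutions of the Vlasov-Maxwell-Boltzmann system]{Magnetohydrodynamic Limit and Large-Time Behavior of Large Solutions to the Vlasov-Maxwell-Boltzmann System in the Whole Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-species hard-sphere Vlasov-Maxwell-Boltzmann system in $\R^3$ for data of any size, assuming only that the relative entropy and the field energy are finite. In the diffusive scaling with Knudsen number $\eps$ and interspecies coupling $\de$, where $\eps\ll\de\le\eps^{1/2+\iota}$ for some $\iota>0$, we prove that solutions converge, globally in time and along subsequences, to Leray solutions of incompressible viscous resistive magnetohydrodynamics. The theorem covers renormalized solutions and also weak limits of approximate solutions, which exist for all data. The main step is a large-data form of the time-frequency estimates of Duan and Strain, which yields a cubic bound on the fluctuations. We also prove, for all values of the parameters, that every such solution returns to the Maxwellian as $t\to\infty$, in a uniformly local norm.
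\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Duan and Strain \cite{DS} proved that small smooth perturbations of a Maxwellian in the two-species Vlasov-Maxwell-Boltzmann system decay in $\R^3$ at the rate of the heat equation. The charge, the current and the electric field decay faster, so that what remains is one fluid and a magnetic field. These are the unknowns of magnetohydrodynamics (MHD), and one expects MHD to govern the slow dynamics of a collisional plasma whatever the size and regularity of the data. For a neutral gas the corresponding statement is the theorem of Golse and Saint-Raymond \cite{GS1,GS2}, which leads from DiPerna-Lions solutions to Leray solutions. For a two-species plasma, MHD has to our knowledge been derived only for small smooth solutions. In this paper we derive Leray solutions of MHD from arbitrary data of finite entropy, in a range of scalings with weak interspecies collisions. We also remove all smallness and smoothness assumptions from the convergence to equilibrium in \cite{DS}, in a weaker norm and without a rate.

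\subsection{Equation and reformulation}
The densities $f_\pm(t,x,v)\ge0$, with $x,v\in\R^3$, satisfy
\begin{equation}\label{VB}
\eps\pa_tf_\pm+v\cdot\na_xf_\pm\pm\de(E+v\times B)\cdot\na_vf_\pm=\frac1\eps Q(f_\pm,f_\pm)+\frac{\de^2}\eps Q(f_\pm,f_\mp),
\end{equation}
and the field $F=(E,B)$ satisfies
\begin{equation}\label{Max}
\begin{aligned}
\eps\pa_tE-\curl B&=-\frac\de{\eps^2}\int v(f_+-f_-)\,dv,&\quad \eps\pa_tB+\curl E&=0,\\
\dv E&=\frac\de{\eps^2}\int(f_+-f_-)\,dv,& \dv B&=0.
\end{aligned}
\end{equation}
Here $Q$ is the hard-sphere operator
\[
Q(f,g)=\frac12\int_{\R^3\times S^2}(f'g_*'-fg_*)|v-v_*|\,d\sigma dv_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
The case $\eps=\de=1$ is the system of \cite{DS}. In general, \eqref{VB}--\eqref{Max} describes particles of charge $\pm\de$, with relative cross-section $\de^2$ between unlike particles, observed on the length scale $\eps^{-1}$ and the time scale $\eps^{-2}$. This scaling belongs to the family studied in \cite[Chapter 2]{AS}. The Debye length is
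\[
\ell=\eps/\de .
\]

Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $G_a=f_a/M$ for $a\in\{+,-\}$. Put $K=E+v\times B$, $\de_{++}=\de_{--}=1$, $\de_{+-}=\de_{-+}=\de$, and
\begin{gather*}
d\mu_v=\tfrac12|v-v_*|M_*\,d\sigma dv_*,\qquad d\mu=d\mu_v\,Mdv,\\
\av\phi=\int\phi M\,dv,\qquad\avv\phi=\int\phi\,d\mu .
\end{gather*}
The measure $\mu$ is invariant under each of the exchanges $v\leftrightarrow v_*$, $v'\leftrightarrow v_*'$ and $(v,v_*)\leftrightarrow(v',v_*')$. With $h(z)=z\log z-z+1$, the free energy is
\[
\CH(f,F)=\frac1{\eps^2}\sum_a\int\av{h(G_a)}\,dx+\frac12\int|F|^2dx .
\]
Data $(f_0,F_0)$ are \emph{admissible} if $f_{0,\pm}\ge0$, $\CH(f_0,F_0)<\infty$, and the last line of \eqref{Max} holds.

In order to include approximate solutions, we allow the collision kernel to be multiplied by factors $\gamma_{ab}(t,x,v,v_*,v',v_*')\in[0,1]$. Define
\begin{equation}\label{q}
q_{ab}=\frac{2\de_{ab}}{\eps^2}\sqrt{\gamma_{ab}}\Big(\sqrt{G_a'G_{b*}'}-\sqrt{G_aG_{b*}}\Big).
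\end{equation}
The renormalized form of \eqref{VB} is then
\begin{multline}\label{ren}
(\eps\pa_t+v\cdot\na_x+a\de K\cdot\na_v)\Phi(G_a)=a\de(E\cdot v)G_a\Phi'(G_a)\\
+\Phi'(G_a)\sum_b\int\Big(\eps\de_{ab}\sqrt{\gamma_{ab}G_aG_{b*}}\,q_{ab}+\frac{\eps^3}4q_{ab}^2\Big)d\mu_v .
\end{multline}
Since $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$, the entropy inequality implies
\begin{equation}\label{ent}
\CH(f(t),F(t))+\frac14\sum_{a,b}\int_0^t\!\!\int\avv{q_{ab}^2}\,dxds\le H
\end{equation}
for every $H\ge\CH(f_0,F_0)$.

\begin{definition}\label{def}
Let $0\le\eta\le1$ and $\Omega_\eta=[0,1/\eta)\times\{|x|<1/\eta\}$. We call $(f,F)$, with $f_\pm\geq0$, an \emph{$\eta$-solution} with data $(f_0,F_0)$ and bound $H\ge\CH(f_0,F_0)$ if the following hold for some $\gamma_{ab}$ and some probability measure $\varpi$ on $\{|x|\le\eta\}$.
\begin{enumerate}
\item $\gamma_{ab}$ is invariant under $(v,v_*)\leftrightarrow(v',v_*')$ and becomes $\gamma_{ba}$ under $(v,v')\leftrightarrow(v_*,v_*')$. For a.e.\ $t<1/\eta$, $\int_{|x|<1/\eta}\avv{1-\gamma_{ab}}dx\le\eta$.
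\item \eqref{ent} holds for a.e.\ $t<1/\eta$.
\item Whenever $\Phi'\in C_c^\infty([0,\infty))$, \eqref{ren} holds weakly in $\Omega_\eta\times\R^3$, with initial value $\Phi(G_{0,a})$.
\item \eqref{Max} holds weakly in $\Omega_\eta$, with initial value $F_0$ and with the right-hand sides convolved with $\varpi$.
\end{enumerate}
A \emph{limit solution} with data $(f_0,F_0)$ is a limit in distributions of $\eta_n$-solutions with bound $\CH(f_0,F_0)$, where $\eta_n\to0$ and the data converge to $(f_0,F_0)$ in distributions.
\end{definition}

A classical or renormalized solution satisfying the entropy inequality is a $0$-solution, hence a limit solution. The existence of renormalized solutions of \eqref{VB}--\eqref{Max} is an open problem \cite{AS}. Lions \cite{Li} introduced limits of approximate solutions as a substitute, and described them by Young measures. We shall not need that description.

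\subsection{Notations and main results}
We write $\nu=1+|v|$, $|\phi|_2=\av{\phi^2}^{1/2}$ and $|\phi|_\nu=\av{\nu\phi^2}^{1/2}$. For a pair $\phi=(\phi_+,\phi_-)$ the squares are summed. $\FP$ is the orthogonal projection of $L^2(Mdv)$ onto the span of the collision invariants $1,v,|v|^2$, and $\phi^\perp=\phi-\FP\phi$. Let
\[
\fD\phi=\phi'+\phi_*'-\phi-\phi_*,\qquad\CL\phi=-\int\fD\phi\,d\mu_v .
\]
We use three classical facts about hard spheres \cite{BGP,CIP}. First,
\begin{equation}\label{gap}
\av{\phi\CL\phi}=\tfrac14\avv{(\fD\phi)^2}\ge c|\phi^\perp|_\nu^2,\qquad c>0 .
\end{equation}
Second, $\phi\mapsto\int\phi'd\mu_v$ is compact on $L^2(Mdv)$. Third, a nonnegative $f\in L^1(\nu^2dv)$ with $f'f_*'=ff_*$ a.e.\ is zero or a Maxwellian.

Set $\Theta=v\otimes v-\frac13|v|^2I$, $\Lambda=\frac12v(|v|^2-5)$, and
\[
\mu_0=\tfrac1{10}\av{\Theta:\CL^{-1}\Theta},\qquad\kappa_0=\tfrac2{15}\av{\Lambda\cdot\CL^{-1}\Lambda},\qquad r_0=\tfrac16\avv{|v'-v|^2}.
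\]
The limit system is
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&2(\pa_tu+u\cdot\na u-\mu_0\Delta u)+\na P=\curl B\times B,&&\dv u=0,\\
&\pa_tB-r_0\Delta B=\curl(u\times B),&&\dv B=0,\\
&\pa_t\theta+u\cdot\na\theta-\kappa_0\Delta\theta=0 .
\end{aligned}\right.
\end{equation}
The factor $2$ is the total mass density. The class of limit solutions is never empty.

\begin{proposition}\label{prop.exi}
For all $\eps,\de>0$ and all admissible data there exists a global limit solution.
\end{proposition}

For the next two theorems we fix $\iota>0$, as small as we like, and assume
\begin{equation}\label{range}
\eps\le\de\le\eps^{\frac12+\iota}.
\end{equation}
The entropy bounds the square of the truncated fluctuation. The dissipation turns out to bound its cube.

\begin{theorem}\label{thm.cube}
Assume \eqref{range}. For all $T,H>0$ there is $C$ such that, for small $\eps$, every $\eta$-solution with $\eta\le\eps^{20}$ and bound $H$ satisfies
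\[
\int_0^T\!\!\int_{|x|\le1/\eps}\av{\min\{|G_\pm-1|,1\}^3}\,dxdt\le C\eps^3|\log\eps|^C .
\]
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm.main}
Let $\eps\to0$ along a sequence, with $\de=\de(\eps)$ satisfying \eqref{range} and $\de/\eps\to\infty$. Let $(f^\eps,F^\eps)$ be limit solutions whose data satisfy $\CH(f_0^\eps,F_0^\eps)\to H<\infty$. Then, along a subsequence, $(G^\eps_{0,\pm}-1)/\eps$ and $B_0^\eps$ have limits $g^{\rm in}_\pm$ and $B^{\rm in}$ in distributions, and
\begin{gather*}
\frac{G_\pm^\eps-1}\eps\to u\cdot v+\theta\,\frac{|v|^2-5}2\quad\text{strongly in }L^1_\loc\big([0,\infty)\times\R^3;L^1(\nu^2Mdv)\big),\\
(E^\eps,B^\eps)\rightharpoonup(0,B)\quad\text{weakly-$*$ in }L^\infty(0,\infty;L^2).
\end{gather*}
Here $(u,B,\theta)$ is a global weak solution of \eqref{MHD}. Its initial values are the solenoidal part of $\frac12\av{v(g_+^{\rm in}+g_-^{\rm in})}$, the field $B^{\rm in}$, and $\frac1{10}\av{(|v|^2-5)(g_+^{\rm in}+g_-^{\rm in})}$. For a.e.\ $t>0$,
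\begin{multline}\label{leray}
\int\big(|u|^2+\tfrac52\theta^2+\tfrac12|B|^2\big)(t)\,dx\\
+\int_0^t\!\!\int\big(2\mu_0|\na u|^2+5\kappa_0|\na\theta|^2+r_0|\na B|^2\big)dxds\le H .
\end{multline}
\end{theorem}

\begin{corollary}\label{cor}
Let $u_0,B_0\in L^2(\R^3)$ be divergence free, and take in Theorem \ref{thm.main} the data $G^\eps_{0,\pm}=\max\{0,1+\eps u_0\cdot v\}$, $F_0^\eps=(0,B_0)$. Then $(u,B)$ is a Leray solution of the MHD system with data $(u_0,B_0)$.
\end{corollary}

Indeed, $h(\max\{0,1+z\})\le z^2$, so dominated convergence gives $H=\|u_0\|_{L^2}^2+\frac12\|B_0\|_{L^2}^2$. The last result holds for all parameters, and in particular for the system of \cite{DS}.

\begin{theorem}\label{thm.time}
Fix $\eps,\de>0$. Every limit solution with admissible data satisfies
\[
\lim_{t\to\infty}\ \sup_{y\in\R^3}\int_t^{t+1}\!\!\int_{|x-y|<1}\int|f_\pm-M|\,dvdxds=0 .
\]
Moreover $F(t+\cdot,y+\cdot)\rightharpoonup0$ in $L^2((0,1)\times\R^3)$ as $t\to\infty$, uniformly in $y$.
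\end{theorem}

\begin{remark}
Theorem \ref{thm.main} assumes no local conservation law, no moment bound beyond the entropy, and no regularity of the field. The data may contain sound waves, plasma oscillations and light waves with energy of order one. None of these affects the limit equations.
\end{remark}

\subsection{Literature, new ideas, and open questions}
Global classical solutions near a Maxwellian were constructed by Guo \cite{Guo} on the torus and by Strain \cite{St} in $\R^3$. After \cite{DS}, the spectrum was analyzed in \cite{LYZ} and soft potentials were treated in \cite{DLYZ}. Jang and Masmoudi \cite{JM} derived MHD formally. For small smooth data, Jiang and Luo \cite{JL} proved the Navier-Stokes-Fourier-Maxwell limit and Zhang \cite{Zh} proved an MHD limit. See \cite{LXZ} for a recent account of the perturbative theory.

For large solutions of the Boltzmann equation \cite{DL1}, the program of Bardos, Golse and Levermore \cite{BGL} was advanced in \cite{GL,LM} and completed in \cite{GS1,GS2}. Hu and Wang \cite{HW} studied an electron-MHD limit of renormalized solutions for one species. The work closest to ours is the monograph of Ars\'enio and Saint-Raymond \cite{AS}, whose convergence theorems are conditional on the existence of renormalized solutions. For one species they obtain weak solutions of the limit system. For two species with $\de/\eps\to\infty$ they take the speed of light comparable to the fluid velocity. They note that no equi-integrability is available there, and they use a modulated entropy method, which leads to dissipative solutions of Navier-Stokes-Fourier-Maxwell systems. At the fluid level, Ars\'enio, Ibrahim and Masmoudi \cite{AIM} derived MHD from Navier-Stokes-Maxwell systems by a frequency analysis of the Lorentz force. Lemma \ref{lem.force} below is in the same spirit.

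The difficulty is that the Lorentz force in the momentum equation is $\ell^{-1}(nE+m\times B)$, where $n$ and $m$ are the differences between the densities and the velocities of the two species. The field is bounded only in $L^2$, and its high frequencies are hardly damped; this is the regularity loss found in \cite{DS}. Qualitative compactness cannot overcome the factor $\ell^{-1}$. We obtain rates in three steps.

First, a bounded truncation $g$ of the fluctuation satisfies a relaxation estimate at each point $(t,x)$, whatever the truncated tail does (Lemma \ref{lem.micro}). The proof resembles a linearity test: a function that is additive on most collisions is close to a collision invariant. Second, we carry out the frequency analysis of the moment and Maxwell equations with sources that are only integrable. The charge and current of the tail are not controlled by the dissipation. We isolate the screening cloud which they induce, and show that it pairs with the field to give a vanishing force (Lemmas \ref{lem.macro} and \ref{lem.force}). Third, where the gas is far from equilibrium we use velocity averaging (Lemma \ref{lem.bad}). The three steps close a single inequality for $\iint|g|_2^3$.

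Several tools are borrowed. The thirteen-moment structure comes from Kawashima \cite{Ka} and \cite{DS}. The square root in \eqref{q}, the velocity truncation and the cancellation in the conservation defects come from \cite{GL,GS2}. Averaging with a force term is due to DiPerna and Lions \cite{DL2}, and we use a resolvent form of it as in \cite{PS}. Sound waves are removed by dispersion, as in \cite{DG}. Theorem \ref{thm.time} follows the compactness and rigidity scheme of \cite{De,DD,Li}. The new point there is that the forces cancel in the product of the two limiting densities, so no flow for the rough field is needed.

Three questions remain open. We do not reach $\de\ge\eps^{1/2}$ in Theorem \ref{thm.main}, and in particular not $\de=1$, where our bound for the tail current is as large as the MHD current. We have no rate in Theorem \ref{thm.time}. Finally, we do not prove that limit solutions are renormalized.

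\subsection{Organization of the paper}
Section \ref{sec.me} contains the moment equations. In Section \ref{sec.diss} we estimate the microscopic, macroscopic and electromagnetic parts of the solution and prove Theorem \ref{thm.cube}. Theorem \ref{thm.main} is proved in Section \ref{sec.lim}. Proposition \ref{prop.exi} and Theorem \ref{thm.time} are proved in Section \ref{sec.time}.

\section{Moment equations}\label{sec.me}

In Sections \ref{sec.me} and \ref{sec.diss} we work under the assumptions of Theorem \ref{thm.cube}. Constants may depend on $T,H,\iota$ and on test functions. Put $L=\log(1/\eps)$. We write $A\lesssim A'$ for $A\le CA'$, and $A\lsl A'$ for $A\le CL^CA'$. By \eqref{range},
\begin{equation}\label{small}
\de\eps^{-1/2}=\eps^{1/2}\ell^{-1}\le\eps^\iota,\qquad\de/\ell\le\eps^{2\iota}.
\end{equation}
Gaussian integrals over $|v|\ge L$ are $O(\eps^\infty)$, that is, smaller than every power of $\eps$.

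Let $\Omega=(0,T+1)\times\{|x|<3/\eps\}$ and $\chi=\chi_0(t)\chi_1(\eps x)$. Here $\chi_0,\chi_1$ are fixed smooth functions with values in $[0,1]$, equal to $1$ on $[0,T]$ and on the unit ball, and vanishing for $t\ge T+1$ and outside the ball of radius $2$. Thus $|\eps\pa_t\chi|+|\na\chi|\lesssim\eps$. Space-time norms are taken over $\Omega$, or over $\R^4$ for functions defined there. Functions with a factor $\chi$ are extended by zero to $\R^4$. The $L^2$ norm is denoted by $\|\cdot\|$.

Fix a smooth $\Phi$ with $\Phi(z)=z-1$ on $[0,2]$, $0\le\Phi'\le1$, and $\Phi'=0$ on $[3,\infty)$. Let $\Upsilon(v)=\chi_1(v/L)$, with $\chi_1$ radial. Define
\begin{gather*}
g_a=\eps^{-1}\Upsilon\Phi(G_a),\qquad\FP g_a=\rho_a+u_a\cdot v+\tfrac12\theta_a(|v|^2-3),\\
D=(n,m)=(\rho_+-\rho_-,\,u_+-u_-).
\end{gather*}
Since $\Phi(z)^2\lesssim(\sqrt z-1)^2\le h(z)$,
\begin{equation}\label{basic}
|g_a|\le2/\eps,\qquad\int_{\R^3}|g|_2^2\,dx\lesssim1\quad\text{for a.e.\ }t .
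\end{equation}
For $|v|>L$ use Young's inequality $G|v|^2/4\le h(G)+e^{|v|^2/4}$. Together with $|z-1-\Phi(z)|\lesssim(\sqrt z-1)^2$, this gives
\begin{equation}\label{tail}
\big\|\av{\nu^2(\sqrt{G_a}-1)^2}\big\|_{L_t^\infty L_x^1}\lsl\eps^2,\qquad
\Big\|\Big\langle\nu^2\Big|\frac{G_a-1}\eps-g_a\Big|\Big\rangle\Big\|_{L_t^\infty L_x^1}\lsl\eps .
\end{equation}
The same bounds hold for the data. By \eqref{tail}, on the support of $\chi$ the charge and current in the Maxwell equations are
\begin{equation}\label{src}
\ell^{-1}\varpi*D+(\varrho,j),\qquad\|(\varrho,j)\|_{L_t^\infty L_x^1}\lsl\de .
\end{equation}
We set $(\varrho,j)=0$ outside that support.

\begin{lemma}\label{lem.mom}
For every polynomial $\psi(v)$,
\begin{multline}\label{mom}
\eps\pa_t\av{\psi g_a}+\dv\av{v\psi g_a}=a\ell^{-1}E\cdot\av{v\psi}+a\de\big(\av{g_aK\cdot\na_v\psi}+E\cdot R_a(\psi)\big)\\
+\sum_b\de_{ab}\avv{\psi q_{ab}}+\eps\CC_a(\psi),
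\end{multline}
where $|R_a(\psi)|\lsl\eps|g|_2^2+O(\eps^\infty)$, and $\CC_a=\CC_a'+\CC_a''$ with
\[
\|\CC_a'(\psi)\|_{L_t^2L_x^1}\lsl1,\qquad\|\CC_a''(\psi)\|_{L^1}\lsl\eps .
\]
\end{lemma}

\begin{proof}
Test \eqref{ren} with $\eps^{-1}\psi\Upsilon M$. As $\Upsilon$ and $M$ are radial, we obtain \eqref{mom} with
\begin{gather*}
R_a(\psi)=\eps^{-1}\big\langle v\psi\big[\Upsilon\big(G_a\Phi'(G_a)-\Phi(G_a)\big)-1\big]+\psi\Phi(G_a)\na\Upsilon\big\rangle,\\
\CC_a'(\psi)=\sum_b\de_{ab}\avv{\psi X_{ab}q_{ab}},\qquad\CC_a''(\psi)=\frac\eps4\sum_b\avv{\psi\Upsilon\Phi'(G_a)q_{ab}^2},
\end{gather*}
where
\begin{equation}\label{X}
\begin{gathered}
X_{ab}=\sqrt{\gamma_{ab}}\,(\alpha_a+\beta_{b*}+\eps\alpha_a\beta_{b*})+\eps^{-1}(\sqrt{\gamma_{ab}}-1),\\
\alpha_a=\eps^{-1}\big(\Upsilon\Phi'(G_a)\sqrt{G_a}-1\big),\qquad\beta_b=\eps^{-1}\big(\sqrt{G_b}-1\big).
\end{gathered}
\end{equation}
The function $z\Phi'-\Phi-1$ is bounded and vanishes on $[0,2]$, so it is $O(\Phi^2)$. This gives the bound on $R_a$. The bound on $\CC_a''$ follows from \eqref{ent}.

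Next, $|\eps\alpha_a|\lesssim1$, $|\alpha_a|\lesssim|g_a|+\eps^{-1}\one_{|v|>L}$ and $|v-v_*|\le\nu\nu_*$. By Cauchy-Schwarz and $\eta\le\eps^{20}$,
\begin{equation}\label{gam}
\eps^{-2}\int_{|x|<3/\eps}\avv{\psi^2(1-\gamma_{ab})}\,dx\lesssim\eps^{-2}\eta^{1/2}\eps^{-3/2}\le\eps^6 .
\end{equation}
With \eqref{basic} and \eqref{tail} we get $\|\avv{\psi^2X_{ab}^2}\|_{L_t^\infty L_x^1}\lsl1$, and the bound on $\CC_a'$ follows.
\end{proof}

\section{Dissipation estimates for large solutions}\label{sec.diss}

The goal of this section is to bound the finite quantity
\[
Y=\iint\chi^2|g|_2^3\,dxdt,
\]
and then to control the Lorentz force. We put $Y_0=L^{C_0}+Y^{2/3}$, where $C_0$ is a large fixed constant.

\subsection{Estimate on the microscopic part}
Let
\[
\fq^2=\eps^4+\sum_{a,b}\big(\avv{q_{ab}^2}+\eps^{-4}\avv{1-\gamma_{ab}}\big),
\]
so that $\|\fq\|_{L^2(\Omega)}\lesssim1$.

\begin{lemma}\label{lem.micro}
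Almost everywhere in $\Omega$,
\begin{align}
|g^\perp|_\nu+\eps^{-1}|\Phi(G_a)^2|_\nu&\lesssim\eps\fq+\eps|g|_2^2,\label{R1}\\
|m|+|\theta_+-\theta_-|&\lesssim\ell\fq+\eps|g|_2^2 .\label{R2}
\end{align}
\end{lemma}

\begin{proof}
Put $w_a=\Phi(G_a)$, so that $|w_a|\le2$ and $|w_a-\eps g_a|_\nu=O(\eps^\infty)$. Number the velocities $v,v_*,v',v_*'$ as $v_1,\dots,v_4$. A subscript $i$ denotes the value at $v_i$, for species $a$ if $i=1,3$ and for species $b$ if $i=2,4$. We claim that
\begin{equation}\label{test}
|w_3+w_4-w_1-w_2|\lesssim\min\big\{1,|\sqrt{G_3G_4}-\sqrt{G_1G_2}|\big\}+\sum_{i<j}|w_iw_j| .
\end{equation}
If all $G_i\le2$, this follows by expanding $G_3G_4-G_1G_2$ with $G_i=1+w_i$. Suppose instead that, say, $G_1>2$, so that $w_1\ge1$. Either some other $|w_j|\ge\frac1{10}$, or $G_1G_2\ge1.8$ and $G_3G_4\le1.21$. In both cases the right side is bounded below, and \eqref{test} holds. By \eqref{q}, the minimum in \eqref{test} is $\lesssim\eps^2|q_{ab}|/\de_{ab}+1-\gamma_{ab}$. Its $L^2(\mu)$ norm is therefore $\lesssim\eps^2\fq/\de_{ab}$.

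For $0<\kappa\le2$ let $S_a=\{v:|w_a|>\max(\kappa,2|\FP w_a|)\}$. Then
\begin{equation}\label{pair}
|w_iw_j|\lesssim\kappa(|w_i^\perp|+|w_j^\perp|)+\kappa^{-1}\big((\FP w)_i^2+(\FP w)_j^2\big)+(\one_S)_i(\one_S)_j .
\end{equation}
To see this, let $|w_j|\le|w_i|$. The case $|w_i|\le2|(\FP w)_i|$ is clear. Otherwise $|w_i|\le2|w_i^\perp|$, and there are three possibilities: $|w_j|\le\kappa$; or $\kappa<|w_j|\le2|(\FP w)_j|$; or both velocities lie in the sets $S$. They give the three terms of \eqref{pair}.

Take $a=b$. We claim that, for $i\ne j$ and uniformly over measurable sets $S$,
\begin{equation}\label{sse}
\mu(v_i\in S,\ v_j\in S)=o(1)\av{\nu\one_S}\qquad\text{as }\av{\one_S}\to0 .
\end{equation}
By symmetry there are two cases. For the pair $(v,v_*)$ the left side is $\lesssim\av{\one_S}\av{\nu\one_S}$. For the pair $(v,v')$ it equals $\av{\one_S\int\one_S'd\mu_v}$. This is $o(\av{\one_S})$, because $\one_S/|\one_S|_2\rightharpoonup0$ and the operator $\phi\mapsto\int\phi'd\mu_v$ is compact.

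Now $\av{\nu\one_{S_a}}\le4\kappa^{-2}|w_a^\perp|_\nu^2$ and $\av{\one_{S_a}}\le\kappa^{-2}|w_a|_2^2$. Combining \eqref{gap} with \eqref{test}--\eqref{sse}, we get
\[
|w_a^\perp|_\nu\lesssim\eps^2\fq+\kappa^{-1}|w_a|_2^2+\big(\kappa+\kappa^{-1}o(1)\big)|w_a^\perp|_\nu,
\]
where $o(1)\to0$ as $|w_a|_2/\kappa\to0$. Fix $\kappa$ small. If $|w_a|_2$ is below an absolute constant, we absorb the last term and find
\[
|w_a^\perp|_\nu\lesssim\eps^2\fq+|w_a|_2^2 .
\]
Otherwise this inequality is trivial, since $w_a$ is bounded. As $w_a^2\lesssim|w_a^\perp|+(\FP w_a)^2$, we have proved \eqref{R1}.

Finally take $(a,b)=(+,-)$ and $\kappa=2$, so that the sets $S_\pm$ are empty. The contribution of $\FP w$ to $w_3+w_4-w_1-w_2$ is $\phi'-\phi$, where $\phi=\FP w_+-\FP w_-$. By \eqref{test}, \eqref{pair} and \eqref{R1},
\[
\avv{(\phi'-\phi)^2}^{1/2}\lesssim\eps^2\fq/\de+|w|_2^2 .
\]
On the five-dimensional space of collision invariants, the left side is a seminorm that vanishes only on constants. This proves \eqref{R2}.
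\end{proof}

Since $\eps|g|_2\lesssim1$, we have $\|\eps\chi|g|_2^2\|^2\lesssim\eps Y$. Hence
\begin{equation}\label{perp}
\big\|\chi|g^\perp|_\nu\big\|^2\lesssim\eps(1+Y),\qquad\iint\chi^2\av{\nu\Phi(G_a)^4}\,dxdt\lesssim\eps^3(1+Y).
\end{equation}

\subsection{Source terms in time-frequency variables}
Let $(\tau,k)$ be dual to $(t,x)$, and put
\[
\omega=\eps\tau,\qquad\zeta=(\omega,k),\qquad[\zeta]=(1+|\zeta|^2)^{1/2},\qquad Z=|\zeta|+\ell^{-1}.
\]
Likewise $[k]=(1+|k|^2)^{1/2}$. For $g$, its moments, $F$, $\varrho$ and $j$, a hat denotes the space-time Fourier transform of the product with $\chi$. Norms on the Fourier side are taken with respect to $d\tau dk$. The letters $\fa,\fb$ denote nonnegative functions of $(\tau,k)$, which may change from line to line, such that
\[
\|\fa\|\lesssim1,\qquad\|\fb\|^2\lesssim\eps(Y+Y_0).
\]
In this notation, \eqref{R2} and \eqref{perp} give
\begin{equation}\label{mhat}
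|\hat g^\perp|_2\lesssim\fb,\qquad|\hat m|\lesssim\ell\fa+\fb .
\end{equation}
Let $N=|(\hat\varrho,\hat j)|\one_{|k|\le1/\eps}$. By \eqref{src} and Plancherel's theorem in $t$, $\sup_k\|N(\cdot,k)\|_{L_\tau^2}\lsl\de$. Therefore
\begin{equation}\label{N}
\|N/[k]\|\lsl\de\eps^{-1/2},\qquad\|N/[k]^{3/2}\|\lsl\de .
\end{equation}

Fix $\pi_0\in C_c^\infty(\{|\zeta|<1\})$ equal to $1$ for $|\zeta|\le\frac12$. We shall use the following standard kernel bound. If a multiplier is supported in $|\zeta|\lesssim\lambda$ and its derivatives of each order $r$ are $O(A\lambda^{-r})$, then its kernel is
\begin{equation}\label{ker}
O\big(A\eps^{-1}\lambda^4(1+\lambda|z|)^{-6}\big),\qquad z=(t/\eps,x).
\end{equation}

We call a distribution $S$ on $\R^4$ \emph{controlled} if $S=S_0+S_1+S_2+S_3$ with
\[
\|S_0\|\lesssim1,\qquad\|\hat S_1/[\zeta]\|^2\lesssim\eps Y_0,\qquad\|S_2\|_{L_t^2L_x^1\cap L^1}+\eps^{-1}\|S_3\|_{L^1}\lesssim\eps Y_0^{1/2}.
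\]

\begin{lemma}\label{lem.src}
Let $S$ be controlled. Then $|\hat S|\lesssim\fa+[\zeta]\fb$ for $|\zeta|\le1/\eps$. Moreover, if $|\pa^rp(\zeta)|\lesssim[\zeta]^{-1-r}$ for all $r\geq0$, then $p\hat S=\hat V_1+\hat V_2+\hat V_3$, where $\hat V_1=p\hat S_0$ and
\[
\|[\zeta]\hat V_1\|\lesssim1,\qquad\|V_2\|^2\lesssim\eps Y_0,\qquad\|V_3\|_{L^1}\lesssim\eps^2Y_0 .
\]
\end{lemma}

\begin{proof}
Over $|\zeta|\le1/\eps$, the integral of $|\hat S_2+\hat S_3|^2/[\zeta]^2$ is at most a constant times
\[
\|S_2\|_{L_t^2L_x^1}^2\int_{|k|\le1/\eps}\frac{dk}{[k]^2}+\|S_3\|_{L^1}^2\,\frac1\eps\int_{|\zeta|\le1/\eps}\frac{d\zeta}{[\zeta]^2}\lesssim\eps Y_0 .
\]
This proves the first claim. For the second, take $\hat V_3=(1-\pi_0(\eps\zeta))p(\hat S_2+\hat S_3)$. Summing \eqref{ker} over dyadic $\lambda\gtrsim1/\eps$ shows that this multiplier has a kernel of $L^1$ norm $O(\eps)$.
\end{proof}

Multiplying \eqref{mom} by $\chi$ gives
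\begin{equation}\label{momF}
i\av{\psi(\omega+v\cdot k)\hat g_a}=a\ell^{-1}\hat E\cdot\av{v\psi}+\hat S_a(\psi),\qquad S_a(\psi)\text{ controlled}.
\end{equation}
Indeed, the terms $\avv{\psi q_{ab}}$, the derivatives of $\chi$ and the $O(\eps^\infty)$ errors go into $S_0$. The terms $\eps\chi\CC_a'$ and $\eps\chi\CC_a''$ are $S_2$ and $S_3$. The two remaining terms go into $S_1$. The nonlinear force is $\lsl\de\chi|F||g|_2$, and its norm in $L_t^2L_x^{6/5}\subset L_t^2H_x^{-1}$ is at most $CL^C\de Y^{1/3}\lesssim(\eps Y_0)^{1/2}$. The initial value contributes $\eps\phi(x)$ times a Dirac mass at $t=0$, with $\|\phi\|_{L^2}\lesssim1$, and
\begin{equation}\label{dirac}
\iint\frac{\eps^2|\hat\phi(k)|^2}{[\zeta]^2}\,d\tau dk\lesssim\eps\|\phi\|_{L^2}^2 .
\end{equation}

In the same way, the Maxwell equations give, for $|k|\le1/\eps$ and all $\omega$,
\begin{equation}\label{MaxF}
\begin{aligned}
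i\omega\hat E-ik\times\hat B&=-\ell^{-1}\hat m-\hat j+O([\zeta]\fb),&\quad\omega\hat B+k\times\hat E&=O([\zeta]\fb),\\
ik\cdot\hat E&=\ell^{-1}\hat n+\hat\varrho+O([\zeta]\fb),&k\cdot\hat B&=O([\zeta]\fb).
\end{aligned}
\end{equation}
Here we removed $\varpi$ by means of $\|\varpi*D-D\|_{L_t^2H_x^{-1}}\lesssim\eta$.

\subsection{Estimate on the macroscopic part}
In the next lemma, $D^\sharp$ is the screening cloud induced by the tail.

\begin{lemma}\label{lem.macro}
There is a splitting $\chi D=D^\flat+D^\sharp$ such that, for all $(\tau,k)$,
\begin{gather}
|\FP\hat g_++\FP\hat g_-|_2+|\hat\theta_\pm|\lesssim\fa/[\zeta]+\fb,\label{M1}\\
|\hat D^\flat|\lesssim\fa/Z+\fb,\qquad|\hat D^\sharp|\lesssim N/(\ell Z^2).\label{M2}
\end{gather}
Moreover $|D^\sharp|\lesssim(\chi+\eps)V_\sharp$ in $\Omega$, where $\|V_\sharp\|_{L_t^\infty L_x^3}\lesssim1$.
\end{lemma}

\begin{proof}
For $\psi=1$, $v$, $\frac12(|v|^2-3)$, $\Theta$, $\Lambda$, the quantities $\av{\psi(\omega+v\cdot k)\FP\hat g_a}$ are
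\begin{equation}\label{13}
\begin{gathered}
\omega\hat\rho_a+k\cdot\hat u_a,\qquad\omega\hat u_a+k(\hat\rho_a+\hat\theta_a),\qquad\tfrac32\omega\hat\theta_a+k\cdot\hat u_a,\\
k\otimes\hat u_a+\hat u_a\otimes k-\tfrac23(k\cdot\hat u_a)I,\qquad\tfrac52k\hat\theta_a .
\end{gathered}
\end{equation}
Among these $\psi$, only $\psi=v$ has $\av{v\psi}\ne0$.

\smallskip\noindent\emph{Step 1. High frequencies.}
The map from $(\hat\rho_a,\hat u_a,\hat\theta_a)$ to \eqref{13} is linear in $\zeta$ and injective for $\zeta\ne0$. So it has a left inverse which is smooth and homogeneous of degree $-1$. Multiply this inverse by $1-\pi_0(\eps\zeta)$ and apply it to \eqref{momF}. Let $V$ be the function with $\hat V=(1-\pi_0(\eps\zeta))(\hat\rho_a,\hat u_a,\hat\theta_a)$. By \eqref{perp}, Lemma \ref{lem.src} and $\eps/\ell\le\eps^{1/2}$,
\[
V=V'+V'',\qquad\|V'\|^2\lesssim\eps(Y+Y_0),\qquad\|V''\|_{L^1}\lesssim\eps^2Y_0 .
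\]
Also $|V|\lesssim1/\eps$ by \eqref{basic} and \eqref{ker}. Hence $|V|^2\lesssim|V'|^2+|V''|/\eps$, and so $|\hat V|\lesssim\fb$.

\smallskip\noindent\emph{Step 2. Low frequencies.}
Let $|\zeta|\le1/\eps$ and $\Sigma=\fa+[\zeta]\fb$. From \eqref{mhat}, \eqref{momF} and \eqref{13},
\begin{equation}\label{low}
|k||\hat u_a|+|\omega||\hat\rho_a|+|\zeta||\hat\theta_a|\lesssim\Sigma,\qquad i\omega\hat u_a+ik\hat\rho_a=a\ell^{-1}\hat E+O(\Sigma).
\end{equation}
The field cancels in the sum over $a$. Treating $|\omega|\ge|k|$ and $|\omega|<|k|$ separately, we get $|\zeta||\FP\hat g_++\FP\hat g_-|_2\lesssim\Sigma$. Since also $|\hat g|_2\lesssim\fa$, this and Step 1 prove \eqref{M1}.

For the difference of the species, \eqref{low} gives
\begin{equation}\label{diff}
|k||\hat m|+|\omega||\hat n|\lesssim\Sigma,\qquad2\ell^{-1}\hat E=i\omega\hat m+ik\hat n+O(\Sigma).
\end{equation}
Take the product of the second relation with $ik$, and use Gauss's law and the first relation. The result is
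\begin{equation}\label{neq}
(|\zeta|^2+2\ell^{-2})\hat n=-2\ell^{-1}\hat\varrho+O(Z\Sigma).
\end{equation}
Next, eliminating $\hat B$ from \eqref{MaxF} gives
\[
\omega^2\hat E+k\times(k\times\hat E)=i\omega(\ell^{-1}\hat m+\hat j)+O(|\zeta|\Sigma).
\]
Inserting \eqref{diff}, we find $\omega^3\hat m=2\ell^{-1}\omega(\ell^{-1}\hat m+\hat j)+O(Z^2\Sigma)$. Multiply by $\omega$ and add $(|k|^4+\ell^{-4})\hat m$. By \eqref{mhat} and \eqref{diff},
\begin{equation}\label{meq}
(\omega^4+|k|^4+\ell^{-4})\hat m=2\ell^{-1}\omega^2\hat j+O\big(Z^3\Sigma+Z^2\ell^{-2}(\ell\fa+\fb)\big).
\end{equation}
Define
\[
\hat D^\sharp=\frac{2\pi_0(\eps\zeta)}\ell\Big(\frac{-\hat\varrho}{|\zeta|^2+2\ell^{-2}},\ \frac{\omega^2\hat j}{\omega^4+|k|^4+\ell^{-4}}\Big).
\]
Since $\ell Z\ge1$, \eqref{M2} follows from \eqref{neq}, \eqref{meq} and Step 1.

\smallskip\noindent\emph{Step 3. The pointwise bound.}
Split the multipliers defining $D^\sharp$ into $O(L)$ dyadic pieces with $\ell^{-1}\le\lambda\lesssim\eps^{-1}$, the first piece being supported in a ball. Each satisfies \eqref{ker} with $A=\ell^{-1}\lambda^{-2}$. The values of $\chi$ at two points of $\Omega$ differ by $O(\eps|z|)$, where $z$ is their rescaled difference. Hence $|D^\sharp|\lesssim(\chi+\eps)V_\sharp$, with
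\[
V_\sharp=\sum_\lambda\ell^{-1}\eps^{-1}\lambda^2(1+\lambda|z|)^{-5}*|(\varrho,j)| .
\]
Each kernel has norm $O(\ell^{-1})$ in $L_t^1L_x^3$. Thus $\|V_\sharp\|_{L_t^\infty L_x^3}\lsl\de/\ell$, which is small by \eqref{small}.
\end{proof}

\subsection{Estimate far from equilibrium}
Lemma \ref{lem.macro} will close the estimate of $Y$ only where $\eps|g|_2$ is small. The next lemma covers the rest.

\begin{lemma}\label{lem.bad}
Let $\kappa,s\in(0,1)$, and let $\eps$ be small in terms of $\kappa$. On the set $\{\eps|g|_2>\kappa\}$ we have $\chi|g|_2\le|V_1|+|V_2|+|V_3|$, where
\[
\|V_1\|_{L_t^2H_x^1}\le C_{\kappa,s},\quad\|V_2\|^2\le\eps(C_\kappa sY+C_{\kappa,s}Y_0),\quad\|V_3\|_{L^1}\le C_{\kappa,s}\eps^2Y_0 .
\]
\end{lemma}

\begin{proof}
Constants in this proof depend on $\kappa$. Take a smooth $\Psi$ with values in $[0,1]$, equal to $0$ for $|z-1|\le\kappa/8$ and to $1$ for $|z-1|\ge\kappa/4$. Take $\phi\in C_c^\infty(\R^3;[0,1])$ with $\av{1-\phi}\le\kappa^2/64$. Then $\eps^2|g|_2^2\le\kappa^2/4+4\sum_a\av{\phi\Psi(G_a)}$. On the set in question, therefore,
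\[
\chi|g|_2\lesssim\sum_a\int W_a\,dv,\qquad W_a=\eps^{-1}\chi\phi M\Psi(G_a).
\]
Fix $a$ and drop it from $W_a$. Let $I$ be the indicator of $\{|G_a-1|\ge\kappa/8,\ v\in\operatorname{supp}\phi\}$. By \eqref{basic} and \eqref{perp},
\begin{equation}\label{Wb}
\iiint\chi^2I\lesssim\eps^3(1+Y),\qquad\|W\|_{L^2_{t,x,v}}^2\lesssim\min\{1,\eps(1+Y)\}.
\end{equation}

Equation \eqref{ren} for $\Psi$ gives
\[
(1+\eps\pa_t+v\cdot\na_x)W=S+\dv_vS'\quad\text{in }\R^4\times\R^3 .
\]
We claim that $S(\cdot,v)$ and $S'(\cdot,v)$ are controlled, with bounds on the norms that are integrable in $v$.
\begin{itemize}
\item The force terms are $O(\de\eps^{-1}\chi I|F|)$. By \eqref{Wb}, their norm in $L_v^1L_t^2L_x^{6/5}$ is $\lesssim\de(1+Y)^{1/3}$.
\item The term $W$ and the terms with derivatives of $\chi$ are bounded in $L^2$. The initial value is covered by \eqref{dirac}.
\item In the collision term write $\sqrt{G_{b*}}=1+\eps\beta_{b*}$, and let $c(v)^2=\sum_b\iiint q_{ab}^2\,d\mu_vdxdt$, which is bounded in $L^1(\operatorname{supp}\phi)$. We get three terms. Their norms are $\lesssim c(v)$ in $L^2$, $\lsl\eps c(v)$ in $L_t^2L_x^1$ by \eqref{tail}, and $\lesssim\eps^2c(v)^2$ in $L^1$.
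\end{itemize}

Put $p=\big(1+s[\zeta]+i(\omega+v\cdot k)\big)^{-1}$. Then
\begin{equation}\label{res}
\int\hat W\,dv=\int s[\zeta]p\hat W\,dv+\int\big(p\hat S-\na_vp\cdot\hat S'\big)dv .
\end{equation}
We have $\int_{\operatorname{supp}\phi}|s[\zeta]p|^2dv\lesssim s$. Indeed, if $|k|/[\zeta]$ is smaller than a suitable constant, then $|p|\lesssim1/[\zeta]$ on $\operatorname{supp}\phi$. Otherwise integration in the direction of $k$ gives the bound $Cs[\zeta]/|k|$. So the first term in \eqref{res} has squared norm $\lesssim s\eps(1+Y)$. The symbols $p$ and $\na_vp$ satisfy the hypothesis of Lemma \ref{lem.src} uniformly on $\operatorname{supp}\phi$, with constants depending on $s$. We apply that lemma and integrate in $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cube}]
By \eqref{perp} and Lemma \ref{lem.macro}, in all of $\Omega$,
\[
\chi|g|_2\lesssim|U_1|+|U_2|+(\chi+\eps)V_\sharp,\qquad\|U_1\|_{L_t^2H_x^1}\lesssim1,\quad\|U_2\|^2\lesssim\eps(Y+Y_0).
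\]
Divide the set $\{\eps|g|_2\le\kappa\}$ according to which of the three terms is largest. The first region contributes to $Y$ at most a constant times
\[
\iint|U_1|^2|g|_2\,dxdt\lesssim\int\|U_1\|_{L_x^4}^2\,dt\lesssim1 .
\]
The second contributes $\lesssim\kappa\eps^{-1}\|U_2\|^2\lesssim\kappa(Y+Y_0)$. In the third, either $\chi\ge\eps$ and $|g|_2\lesssim V_\sharp$, or $\chi^2|g|_2^3\lesssim|g|_2^2$. So it contributes $O(1)$.

On $\{\eps|g|_2>\kappa\}$ we argue in the same way with Lemma \ref{lem.bad}. Where $V_3$ is largest we use $\chi^2|g|_2^3\lesssim\eps^{-2}|V_3|$. Altogether,
\[
Y\le(C\kappa+C_\kappa s)Y+C_{\kappa,s}\big(L^{C_0}+Y^{2/3}\big),
\]
with $C$ independent of $\kappa$ and $s$. Choosing first $\kappa$ and then $s$ small, we obtain
\begin{equation}\label{Y}
Y\lsl1 .
\end{equation}
Finally $|g_a|^3\lesssim|\FP g_a|^3+\eps^{-1}|g_a^\perp|^2$, so the theorem follows from \eqref{perp}.
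\end{proof}

\subsection{Estimate on the electromagnetic field}
From now on $\|\fb\|\lsl\eps^{1/2}$. By \eqref{small}, $\|\fb\|/\ell\to0$, and in particular $\fb$ is of the form $\ell\fa$. Let $F^\lo$ be the part of $\chi F$ with spatial frequencies $|k|\le\ell^{-3/2}$. We say that a family is \emph{regular in $x$} if it is the sum of a family bounded in $L_t^2H_x^1$ and a family tending to $0$ in $L^2$.

\begin{lemma}\label{lem.force}
Let $\eps\to0$ and $\ell\to0$. Then $E^\lo\to0$ in $L^2$, $B^\lo$ is regular in $x$, $D^\flat/\ell$ is bounded in $L^2$, and $D^\sharp/\ell\to0$ in $L_t^2H_x^{-1}$. For every $\phi\in C_c^\infty(\R^3)$,
\begin{equation}\label{force}
\ell^{-1}\int\phi\,\big(D\otimes F-D^\flat\otimes F^\lo\big)dx\to0\quad\text{in }L^1(0,T).
\end{equation}
\end{lemma}

\begin{proof}
We first show that, for all $(\tau,k)$,
\begin{equation}\label{EB}
|\hat E|\lesssim\ell\fa+\ell|k|\fb+\frac N{[k]},\qquad|\hat B|\lesssim\ell\fa+\ell|k|\fb+\frac{\fa+N}{[k]} .
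\end{equation}
If $|k|\ge1/(8\eps)$, then $\ell|k|\gtrsim1/\de$, and it suffices to note that $\de|\hat F|\lesssim\fb$. So let $|k|<1/(8\eps)$. If $|\omega|>2(|k|+\ell^{-1})$, then \eqref{MaxF} and \eqref{mhat} give $|\hat F|\lesssim(\fa+N)/|\omega|+\fb$, which implies \eqref{EB}. In the remaining case $|\zeta|\le1/\eps$ and $Z\lesssim|k|+\ell^{-1}$. Then \eqref{diff} and \eqref{M2} give $|\hat E|\lesssim\ell\fa+\ell Z\fb+N/Z$, and \eqref{MaxF} gives $[\zeta]|\hat B|\lesssim[\zeta](|\hat E|+\fb)+\fa+N$. This proves \eqref{EB}.

For $|k|\le\ell^{-3/2}$, the term $\ell|k|\fb$ has norm $\lsl(\eps/\ell)^{1/2}=\de^{1/2}$. Together with \eqref{N}, this proves the claims on $F^\lo$. The claims on $D^\flat$ and $D^\sharp$ follow from \eqref{M2} and \eqref{N}.

For small $\eps$ we have $\chi=1$ on $(0,T)\times\operatorname{supp}\phi$. There
\[
D\otimes F-D^\flat\otimes F^\lo=D^\flat\otimes(\chi F-F^\lo)+D^\sharp\otimes\chi F .
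\]
By \eqref{M2}, $\phi D^\flat$ is the sum of a term bounded in $L_t^2H_x^1$ and a term of $L^2$ norm $o(\ell)$. So the part of $\phi D^\flat/\ell$ with $|k|>\ell^{-3/2}$ has norm $O(\ell^{1/2})+o(1)$. This disposes of the first product.

For the second product use the weight
\[
w(k)=\frac{(1+\ell|k|)^2}{[k]}+\de[k]^{1/2}.
\]
By \eqref{EB}, \eqref{N} and $\fb\lesssim\ell\fa$, we have $\|\hat F/w\|\lsl1$. Since $|\hat D^\sharp|/\ell\lesssim N(1+\ell|k|)^{-2}$,
\[
\|w\hat D^\sharp/\ell\|\lesssim\|N/[k]\|+\de\ell^{-2}\|N/[k]^{3/2}\|\lsl\de\eps^{-1/2}+(\de/\ell)^2\lesssim\eps^\iota .
\]
Finally $w(k)\lesssim[k-k']^3w(k')$, so multiplication by $\phi$ is uniformly bounded for the weighted norm. Cauchy-Schwarz now gives \eqref{force}.
\end{proof}

\section{The magnetohydrodynamic limit}\label{sec.lim}

We first prove the conclusions of Theorem \ref{thm.main} for a sequence of $\eta$-solutions with $\eta\le\eps^{20}$ and with bounds tending to $H$. We pass to subsequences freely, and let $T\to\infty$ by a diagonal argument. Local convergence means convergence on the sets $(0,T)\times\{|x|<R\}$. Limits are marked with a bar.

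By \eqref{R1} and \eqref{Y},
\begin{equation}\label{rate}
\big\|\chi\big(|g^\perp|_\nu+\eps|g_a^2|_\nu+\eps|g|_2^2\big)\big\|\lsl\eps^{1/2},\qquad\iint\chi^2\av{\nu\one_{G_a>2}}\,dxdt\lsl\eps^3 .
\end{equation}
By Lemma \ref{lem.macro}, \eqref{N} and \eqref{R2}, the families $\chi\FP g_\pm$ are regular in $x$, and their difference tends to $0$ in $L^2$. So we may assume that, weakly,
\[
g_\pm\rightharpoonup\bar g=\bar\rho+\bar u\cdot v+\tfrac12\bar\theta(|v|^2-3),\qquad F\rightharpoonup(0,\bar B),\qquad q_{ab}\rightharpoonup\bar q_{ab},
\]
where $\bar\rho,\bar u,\bar\theta,\bar B\in L_t^\infty L_x^2\cap L_t^2H_x^1$. By \eqref{R2} and \eqref{rate} we may also assume $m/\ell\rightharpoonup J$ and $(\theta_+-\theta_-)/\ell\rightharpoonup J_0$ in $L^2_\loc$. From \eqref{Max} and \eqref{src},
\begin{equation}\label{amp}
J=\curl\bar B,\qquad\dv\bar B=0 .
\end{equation}

\subsection{Conservation laws}

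\begin{lemma}\label{lem.def}
If $\psi$ is a collision invariant, then $\CC_a(\psi)\to0$ in $L^1_\loc$.
\end{lemma}

\begin{proof}
By the proof of Lemma \ref{lem.mom}, all terms except $\avv{\psi X_{aa}q_{aa}}$ have $L^1$ norm $\lsl\de$. Drop the index $a$. The last term of $X$ in \eqref{X} is harmless by \eqref{gam}. The symmetries of $\mu$, $\gamma$ and $q$ give
\[
\avv{\psi\sqrt\gamma(\FP g+\FP g_*)q}=\tfrac12\avv{(\psi+\psi_*)\sqrt\gamma(\FP g+\FP g_*)q}=0 .
\]
It is therefore enough to show that
\begin{equation}\label{goal}
\psi\big(\alpha+\beta_*+\eps\alpha\beta_*-\tfrac12\FP g-\tfrac12\FP g_*\big)\to0\quad\text{in }L^2_\loc(dtdx;L^2(\mu)).
\end{equation}
For $|v|\le L$ we have $|\alpha-g/2|\lesssim\eps g^2$. By \eqref{rate}, $|\psi(\alpha-\frac12\FP g)|_\nu\to0$ in $L^2_\loc$, because polynomial weights cost only powers of $L$.

Next we show that $|\beta-\frac12\FP g|_\nu\to0$ in $L^2_\loc$. Fix $A\ge e^2$. Where $G\le A$ we have $|\beta-g/2|\le C_A(\eps g^2+\eps^{-1}\one_{|v|>L})$, and \eqref{rate} applies. Where $G>A$ we have $|\beta-g/2|^2\lesssim G/\eps^2$. There, distinguishing whether or not $\log G\ge|v|^2/10$, we find
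\[
\nu G\lesssim(\log A)^{-1/2}h(G)+\nu e^{|v|^2/10}\one_{G>2}.
\]
Since $\nu e^{|v|^2/10}\in L^4(Mdv)$, H\"older's inequality and \eqref{rate} show that the last term contributes $\lsl\eps^{-2}\eps^{9/4}$ on bounded sets. The other term contributes $O((\log A)^{-1/2})$. Let $\eps\to0$ and then $A\to\infty$.

Finally write $\eps\alpha\beta_*=\eps\alpha(\beta_*-\frac12\FP g_*)+\frac12\eps\alpha\FP g_*$. The first part gives a vanishing contribution to \eqref{goal}, since $\eps\alpha$ is bounded. The contribution of the second has $L^2(\mu)$ norm
\[
\lesssim\eps|g|_2|\psi\alpha|_\nu\lesssim|\psi(\alpha-\tfrac12\FP g)|_\nu+\eps|g|_2^2,
\]
which tends to $0$ in $L^2_\loc$.
\end{proof}

For collision invariants, $\avv{\psi q_{aa}}=0$ and $\avv{\psi(q_{+-}+q_{-+})}=0$. Put
\[
U=u_++u_-,\quad\mathsf p=\sum_a(\rho_a+\theta_a),\quad\mathsf s=\sum_a\big(\tfrac32\theta_a-\rho_a\big),\quad y_a=\frac{g_a^\perp}\eps,\quad y=y_++y_- .
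\]
Sum \eqref{mom} over $a$ for $\psi=v$, $\frac13|v|^2$ and $\frac12(|v|^2-5)$, and divide by $\eps$:
\begin{align}
\pa_tU+\eps^{-1}\na\mathsf p+\dv\av{\Theta y}&=\ell^{-1}(nE+m\times B)+e_1,\label{cU}\\
\pa_t\mathsf p+\tfrac53\eps^{-1}\dv U+\tfrac23\dv\av{\Lambda y}&=\tfrac23\ell^{-1}m\cdot E+e_2,\label{cp}\\
\pa_t\mathsf s+\dv\av{\Lambda y}&=\ell^{-1}m\cdot E+e_3 .\label{cs}
\end{align}
Each $e_i$ has the form $\sum_a(a\ell^{-1}E\cdot R_a+\CC_a)$. By \eqref{rate}, $\|\chi\ell^{-1}E\cdot R_a\|_{L^1}\lsl\eps^{1/2}/\ell$. Thus $\|\chi e_i\|_{L^1}\lsl1$, and $e_i\to0$ in $L^1_\loc$ by Lemma \ref{lem.def}. Recall also that
\begin{equation}\label{ybd}
|y_a|_\nu\lesssim\fq+|g|_2^2 .
\end{equation}

Now take the difference over $a$ of \eqref{mom} with $\psi=v$, divide by $\de$, and take the curl. The linear field term becomes $2\eps^{-1}\curl E=-2\pa_tB$. Hence
\begin{equation}\label{ohm}
\pa_t(2B+\ell\curl m)=\curl\big(U\times B+(\rho_++\rho_-)E+\avv{v(q_{+-}-q_{-+})}+e_4+\dv e_5\big).
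\end{equation}
Here $e_4=E\cdot(R_++R_-)+\ell(\CC_+-\CC_-)$ and $e_5=-\ell\av{\Theta(y_+-y_-)}$ both tend to $0$ in $L^1_\loc$.

\subsection{Strong compactness}

\begin{lemma}\label{lem.cpt}
We have $|g_\pm-\bar g|_2\to0$ and $B^\lo\to\bar B$ in $L^2_\loc$. Moreover $\dv\bar u=0$ and $\bar\rho+\bar\theta=0$.
\end{lemma}

\begin{proof}
Suppose that $\phi\in L^2(\R^3)$ has spectrum in $|k|\le R$. Polar coordinates, Plancherel's theorem in $t$ and Cauchy-Schwarz on spheres give
\begin{equation}\label{disp}
\sup_x\int_\R\big|e^{\pm it|\na|/\eps}\phi(x)\big|^2dt\lesssim\eps R^2\|\phi\|_{L^2}^2 .
\end{equation}
Multiply \eqref{cU} and \eqref{cp} by $\chi$ and restrict to $|k|\le R$. The gradient part of $\chi U$, together with $\chi\mathsf p$, solves the acoustic system with speed $\sqrt{5/3}/\eps$. The data are bounded in $L^2$. By \eqref{basic}, \eqref{ybd}, $|\na\chi|\lesssim\eps$ and Bernstein's inequality, the source has norm at most $C_RL^C\ell^{-1}$ in $L^1(0,T;L^2)$. By Duhamel's formula and \eqref{disp}, the solution is $O(L^C\eps^{1/2}/\ell)=o(1)$ in $L^2_\loc$. The frequencies $|k|>R$ are small by regularity in $x$. So $\mathsf p$ and the gradient part of $\chi U$ tend to $0$ in $L^2_\loc$.

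Let $\phi\in C_c^\infty(\R^3)$, divergence free when it is paired with $U$. By \eqref{cU}, \eqref{cs}, \eqref{ohm} and Lemma \ref{lem.force}, the functions
\[
\int U\cdot\phi\,dx,\qquad\int\mathsf s\,\phi\,dx,\qquad\int(2B+\ell\curl m)\cdot\phi\,dx
\]
are bounded in $W^{1,1}(0,T)$, hence precompact in $L^2(0,T)$. The last one differs from $2\int B^\lo\cdot\phi\,dx$ by $o(1)$. The solenoidal part of $\chi U$, as well as $\chi\mathsf s$ and $B^\lo$, is regular in $x$. By the usual argument with Rellich's theorem, these three families are precompact in $L^2_\loc$. The lemma follows, since $g^\perp\to0$ and $\FP g_+-\FP g_-\to0$.
\end{proof}

With \eqref{tail}, this gives the strong convergence stated in Theorem \ref{thm.main}. Lemma \ref{lem.force} now shows that, when tested with smooth functions of bounded support in $[0,T]\times\R^3$,
\begin{equation}\label{lor}
\ell^{-1}(nE+m\times B)\to J\times\bar B,\qquad\ell^{-1}m\cdot E\to0 .
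\end{equation}

\subsection{Viscosity, heat conduction and Ohm's law}
Consider the set of $(t,x,v,v_*,\sigma)$ where the four velocities have length at most $L$, the four values of $G$ are at most $2$, and $\gamma_{ab}\ge1-\eps$. On this set,
\begin{multline}\label{ident}
\de_{ab}\Big(\frac{g_a'+g_{b*}'-g_a-g_{b*}}\eps+g_a'g_{b*}'-g_ag_{b*}\Big)\\
=q_{ab}\,\frac{\sqrt{G_a'G_{b*}'}+\sqrt{G_aG_{b*}}}{2\sqrt{\gamma_{ab}}} .
\end{multline}
The last factor is bounded there and tends to $1$ in measure. By \eqref{rate} the complement has local measure $\lsl\eps^3$, while the left side is always $O(\eps^{-2})$. Hence the left side of \eqref{ident} converges to $\bar q_{ab}$ weakly in $L^1_\loc(dtdx;L^1(\mu))$.

Let $a=b$. By \eqref{ybd} and Lemma \ref{lem.cpt}, $|y_a|_\nu$ is locally equi-integrable. So we may assume $y_a\rightharpoonup\bar y_a$ in $L^1_\loc(dtdx;L^2(\nu Mdv))$. Since $\fD\bar g=0$, we have $\bar g'\bar g_*'-\bar g\bar g_*=-\frac12\fD(\bar g^2)$. Therefore
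\[
\bar q_{aa}=\fD z_a,\qquad z_a=\bar y_a-\tfrac12(\bar g^2)^\perp .
\]
Pass to the limit in \eqref{mom} for a polynomial $\psi$ with $\FP\psi=0$. This gives $\av{\psi v\cdot\na\bar g}=\avv{\psi\bar q_{aa}}=-\av{\psi\CL z_a}$. Polynomials are dense in $L^2(\nu Mdv)$, so
\begin{equation}\label{za}
z_a=-\CL^{-1}\Theta:\na\bar u-\CL^{-1}\Lambda\cdot\na\bar\theta .
\end{equation}
By rotation invariance,
\[
\av{\Theta_{ij}\CL^{-1}\Theta_{kl}}=\mu_0\big(I_{ik}I_{jl}+I_{il}I_{jk}-\tfrac23I_{ij}I_{kl}\big),\qquad\av{\Lambda\otimes\CL^{-1}\Lambda}=\tfrac52\kappa_0I .
\]
Computing the Gaussian moments of $\bar g^2$, we obtain
\begin{equation}\label{flux}
\begin{aligned}
\av{\Theta\bar y_a}&=\bar u\otimes\bar u-\tfrac13|\bar u|^2I-\mu_0(\na\bar u+\na\bar u^T),\\
\av{\Lambda\bar y_a}&=\tfrac52(\bar u\bar\theta-\kappa_0\na\bar\theta).
\end{aligned}
\end{equation}

Let $a\ne b$. The quadratic terms in \eqref{ident} now carry a factor $\de$, and $g^\perp/\ell\to0$ by \eqref{rate}. Hence
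\begin{equation}\label{qpm}
\bar q_{+-}=-\bar q_{-+}=J\cdot(v'-v)+\tfrac12J_0(|v'|^2-|v|^2).
\end{equation}
By symmetry, $\avv{v\otimes(v'-v)}=-\frac12\avv{(v'-v)\otimes(v'-v)}=-r_0I$. The term with $J_0$ drops out by parity, so
\begin{equation}\label{fric}
\avv{v(\bar q_{+-}-\bar q_{-+})}=-2r_0J .
\end{equation}

\subsection{Proof of Theorem \ref{thm.main}}
Pass to the limit in the weak forms of \eqref{cU}, \eqref{cs} and \eqref{ohm}, using divergence-free test fields in the first. By \eqref{amp}, \eqref{lor}, \eqref{flux}, \eqref{fric} and Lemma \ref{lem.cpt}, $(\bar u,\bar B,\bar\theta)$ solves \eqref{MHD}. The weak forms include the initial values. By \eqref{basic} and \eqref{tail} at $t=0$, these converge along a subsequence to the values stated in the theorem.

Along a subsequence, $(G_a-1)/\eps\to\bar g$ and $B^\lo\to\bar B$ almost everywhere. By Fatou's lemma, for a.e.\ $t$,
\[
\liminf\CH(f(t),F(t))\ge\int\big(\av{\bar g^2}+\tfrac12|\bar B|^2\big)dx,\qquad\av{\bar g^2}=|\bar u|^2+\tfrac52\bar\theta^2 .
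\]
By \eqref{za} and \eqref{qpm},
\[
\frac14\int\avv{\bar q_{aa}^2}dx=\int\big(\mu_0|\na\bar u|^2+\tfrac52\kappa_0|\na\bar\theta|^2\big)dx,\qquad\frac14\avv{\bar q_{+-}^2+\bar q_{-+}^2}\ge r_0|J|^2 .
\]
Thus \eqref{leray} follows from \eqref{ent} by lower semicontinuity.

It remains to treat limit solutions. By lower semicontinuity of $\CH$, their fluctuations $(G^\eps-1)/\eps$, their fields and their data are bounded in $L^1_\loc$. So these converge in distributions along a subsequence. Fix a countable dense family of test functions. For each $\eps$, every sufficiently late approximant has $\eta\le\eps^{20}$. Its fluctuation, field and data also agree with those of the limit solution up to $\eps$ on the first $\lfloor1/\eps\rfloor$ test functions.

Any choice of such approximants, one for each $\eps$, has the same distributional limit as the limit solutions. By what we have proved, this limit satisfies \eqref{MHD} and \eqref{leray}, and the fluctuations of the approximants converge to it strongly. The approximants may be chosen as late as we like, and norms are lower semicontinuous. So the fluctuations of the limit solutions converge strongly as well. \qed

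\section{Existence and large-time behavior}\label{sec.time}

In this section $\eps$ and $\de$ are arbitrary fixed positive numbers, and $n$ is an integer.

\subsection{Proof of Proposition \ref{prop.exi}}
Let $H=\CH(f_0,F_0)$. Let $\varpi_n$ be an even smooth probability density supported in $|x|\le1/n$. Let $c_n(s)=c(s/n)$, where $c$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_n(x)=c_n(|x|)$ and
\begin{gather*}
\gamma_{ab}=\chi_n(x)\,c_n(|v|^2+|v_*|^2)\,c_n(G_a+G_{b*}+G_a'+G_{b*}'),\\
f_0^n=\tfrac1nM+\big(1-\tfrac1n\big)f_0,\qquad\tilde F_0=\big(1-\tfrac1n\big)\varpi_n*F_0 .
\end{gather*}
By convexity, $\CH(f_0^n,\tilde F_0)\le H$. Let $Q^n_a(f)$ be the right side of \eqref{VB} with the factors $\gamma_{ab}$, evaluated at the positive part of $f$. It is bounded and supported in a fixed compact set of $(x,v)$. It is globally Lipschitz in $L^1$ of that set, and $Q_a^n\ge-C_n\max\{f_a,0\}$.

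Let $\mathcal X$ be the space of fields in $C([0,n];C^1(\R^3))$ that vanish for $|x|\ge2n$. For $F\in\mathcal X$, the characteristic flows preserve volume and change $|v|$ by a bounded amount. Picard iteration along the flows gives a unique solution $f$ of the truncated kinetic equation with data $f_0^n$. It is bounded below by a positive constant on compact sets.

By the entropy bound, $f_0^n\le CM^{1/2}+f_1$ with $\nu^2f_1\in L^1(\R^6)$. Hence $\int_{|x|\le2n}\int\nu^2f\,dvdx$ is bounded, uniformly for $t\le n$ and for $F$ in bounded sets. Let $J_f=\de\eps^{-2}\int v(f_+-f_-)dv$. Differentiating $Mh(G_a)$ along characteristics gives
\begin{equation}\label{entn}
\CH(f(t),0)+\frac14\sum_{a,b}\int_0^t\!\!\int\avv{q_{ab}^2}\,dxds\le\CH(f_0^n,0)+\frac1\eps\int_0^t\!\!\int E\cdot J_f\,dxds .
\end{equation}

Let $\tilde F\in C([0,n];L^2)$ solve the first line of \eqref{Max} with current $\varpi_n*(\chi_nJ_f)$ and data $\tilde F_0$. Let $\mathcal R$ be the radial retraction of $L^2$ onto the ball of radius $\sqrt{2H}+1$, and define
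\[
\mathcal TF=\chi_n\,\varpi_n*\mathcal R\tilde F .
\]
The range of $\mathcal T$ is bounded in $C([0,n];C^2)$, and bounded sets are mapped to sets equicontinuous in time. So $\mathcal T$ is compact on $\mathcal X$. It is also continuous. Indeed, if the fields converge in $\mathcal X$, the flows converge locally uniformly. Then $f$ converges in $L_t^\infty L^1_\loc$ by Gronwall's inequality, and $\chi_nJ_f$ converges in $L_t^\infty L^1$ by the moment bound. Schauder's theorem gives a fixed point $F$.

As long as $\mathcal R\tilde F=\tilde F$, we have $\frac d{dt}\frac12\int|\tilde F|^2dx=-\eps^{-1}\int E\cdot J_f\,dx$. Adding \eqref{entn} gives $\int|\tilde F|^2dx\le2H$. By continuity the retraction is never active. Since $\|F\|_{L^2}\le\|\tilde F\|_{L^2}$, \eqref{ent} holds on $[0,n]$.

The chain rule along characteristics gives \eqref{ren}. Charge is conserved, because $\int Q_a^ndv=0$. So $F$ satisfies all four Maxwell equations for $|x|<n-2$, with $\varpi=\varpi_n*\varpi_n$. Finally, for $|x|\le n$,
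\[
1-\gamma_{ab}\le\tfrac1n\big(|v|^2+|v_*|^2+G_a+G_{b*}+G_a'+G_{b*}'\big).
\]
Hence $\int_{|x|<R}\avv{1-\gamma_{ab}}dx\le C(1+R^3)/n$ for $R\le n$. We have constructed $\eta_n$-solutions with $\eta_n\to0$. By \eqref{ent}, a subsequence converges weakly in $L^1_\loc$. \qed

\subsection{Proof of Theorem \ref{thm.time}}
Let $t_j\to\infty$ and $y_j\in\R^3$. The dissipations of the approximants are measures in $t$ of bounded mass, and a subsequence converges vaguely to a finite measure. The mass which this measure gives to $[t_j,t_j+1]$ tends to $0$. For each $j$ choose a sufficiently late approximant and translate it by $(t_j,y_j)$.

We obtain a sequence $(f^j,F^j)$ on $(0,1)\times\R^3$ with bounded free energy. It satisfies the approximate equations on balls that exhaust $\R^3$. Moreover $q^j_{ab}\to0$ in $L^2$, $\gamma^j_{ab}\to1$ locally in measure, and $\varpi^j$ tends to a Dirac mass. By lower semicontinuity, it suffices to show that a subsequence satisfies $f^j_\pm\to M$ in $L^1_\loc(dtdx;L^1(dv))$ and $F^j\rightharpoonup0$. Let $F=(E,B)$ now denote a weak limit of $F^j$.

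\smallskip\noindent\emph{Step 1. Weak limits of powers.}
Fix $\beta\in\{\frac14,\frac12\}$, and let $s_a$ be a weak limit of $(G_a^j)^\beta$. Then $s_a-1\in L_t^\infty L^2(Mdvdx)$. If $\Phi'\in C_c^\infty$, the collision term in \eqref{ren} tends to $0$ in $L^1_\loc$, and the velocity averages of $\Phi(G_a^j)$ are precompact in $L^2_\loc$. This is the averaging lemma, and it can be read off from \eqref{res} after localization: the first term is $O(s^{1/2})$ in $L^2$, the second is precompact in $L^1_\loc$, and the averages are bounded.

Take $\Phi(1)=1$ and $\Phi'=\beta z^{\beta-1}$ times a cutoff equal to $1$ on $[1/A,A]$. Then
\[
|\Phi(z)-z^\beta|+|z\Phi'(z)-\beta z^\beta|\lesssim A^{-\beta}+z^\beta\one_{z>A}.
\]
At $z=G_a^j$ this is uniformly small in $L^2_\loc(dtdx;L^2(Mdv))$ for large $A$, by the entropy bound. So the velocity averages of $(G_a^j)^\beta$ converge strongly in $L^2_\loc$, and we may pass to the limit in \eqref{ren}. The function $\phi_a=s_aM^\beta$ satisfies
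\begin{equation}\label{vl}
(\eps\pa_t+v\cdot\na_x+a\de K\cdot\na_v)\phi_a=0 .
\end{equation}
The convergence of averages also gives $(G_a^jG_{b*}^j)^\beta\to s_as_{b*}$ in distributions, and likewise for the primed product. These products are locally equi-integrable, and by \eqref{q} their difference tends to $0$ in measure. Therefore
\begin{equation}\label{fe}
\phi_a'\phi_{b*}'=\phi_a\phi_{b*}\quad\text{a.e., for all }a,b .
\end{equation}

\smallskip\noindent\emph{Step 2. The product of the two species.}
By Jensen's inequality, $\phi_a^{1/\beta}$ is at most the weak limit of $f_a^j$. So for a.e.\ $(t,x)$ it lies in $L^1(\nu^2dv)$, and by \eqref{fe} it is zero or a Maxwellian. If its density is $\varrho\in L^1_\loc$ and its temperature is $\vartheta$, then
\[
\int_{|v|\le R}|\na_v\phi_a|\,dv\le C_R\varrho^\beta\vartheta^{-3\beta/2}\min\{\vartheta,\vartheta^{-1/2}\}\le C_R\varrho^\beta\in L^2_\loc .
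\]
Thus $K\cdot\na_v\phi_a\in L^1_\loc$. By \eqref{vl}, $\phi_\pm$ are absolutely continuous on almost every free characteristic line. Where both are nonzero, \eqref{fe} with $a\ne b$ shows that $\phi_+/\phi_-$ does not depend on $v$. Hence $\phi_-\na_v\phi_+=\phi_+\na_v\phi_-$ a.e., the two forces cancel, and $s_+s_-$ is constant on almost every line.

Choose generic times $t_1\ne t_2$. For a.e.\ $(x_1,x_2)$,
\[
(s_+s_-)(t_1,x_1,v)=(s_+s_-)(t_2,x_2,v),\qquad v=\eps\frac{x_2-x_1}{t_2-t_1}.
\]
Whether the left side vanishes depends only on $x_1$, and whether the right side vanishes depends only on $x_2$. Since $s_\pm-1\in L^2$, both sides are positive a.e. Their logarithm is a polynomial of degree at most two in $x_1$ and in $x_2$ separately, so it is a polynomial. Thus $\log(s_+s_-)(t_1,x,v)$ is a polynomial in $(x,v)$. For a.e.\ $v$ and every $\lambda>0$, its modulus exceeds $\lambda$ only on a set of $x$ of finite measure. So it vanishes, and $s_\pm=e^{\pm\beta V_\beta(t,x)}$ for some function $V_\beta$.

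\smallskip\noindent\emph{Step 3. Conclusion.}
The weak limit of $(G_a^j)^{1/2}$ is at least the square of the weak limit of $(G_a^j)^{1/4}$. Using this for both signs, we get $V_{1/2}=V_{1/4}=:V$, and equality holds. So $(G_a^j)^{1/4}$ converges strongly. By the entropy bound and Vitali's theorem, $G_\pm^j\to e^{\pm V}$ in $L^1_\loc(dtdx;L^1(\nu Mdv))$.

For $\beta=\frac12$, \eqref{vl} gives $\na s_\pm=\pm\frac\de2Es_\pm$. Since $s_+-s_-=2\sinh(V/2)$, it follows that $V(t)\in H^1(\R^3)$ and $\na V=\de E$. Gauss's law becomes
\[
\Delta V=2\de^2\eps^{-2}\sinh V,\qquad\sinh V\in L^1_\loc .
\]
Testing with $\tanh V$ times an expanding cutoff yields $V=0$. Hence $f_\pm^j\to M$ and $E=0$. The remaining Maxwell equations give $\curl B=0$ and $\dv B=0$. As $B(t)\in L^2(\R^3)$, we conclude that $B=0$. \qed

\end{document}
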